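\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
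\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\capa}{cap}

\title{Second eigenvalue multiplicity and graph minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cheng's theorem and its discrete versions bound second eigenvalue multiplicity using planarity. Jiang, Tidor, Yao, Zhang, and Zhao bounded it for all connected bounded degree graphs, and Haiman, Schildkraut, Zhang, and Zhao gave examples where it is large. We ask what structure a graph needs in order to have high second eigenvalue multiplicity.

We prove that a connected graph with maximum degree $\Delta$ and second eigenvalue multiplicity $m\ge 2\Delta$ contains \emph{every} graph with at most $cm/\log m$ edges (and no isolated vertices) as a minor. This holds for arbitrary positive edge weights, and it is tight up to a factor $m^{o(1)}$.

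It follows that for every graph $H$ with $h$ edges, the maximum second eigenvalue multiplicity of a connected bounded degree $H$-minor-free graph is $h^{1+o(1)}$. For every graph $G$, we determine the maximum multiplicity over the connected weighted subgraphs of $G$ up to a subpolynomial factor: stars and expander minors are the only sources of high multiplicity. We also show that the answer for $n$-vertex subgraphs of $\ZZ^d$, $d\ge3$, is $n^{1-1/d+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Second eigenvalue multiplicity}

Eigenvalues of a graph are those of its adjacency matrix, listed as $\lambda_1\ge\lambda_2\ge\cdots$. In a \emph{weighted graph} each edge has a positive weight, which is used as its matrix entry; degrees still count edges. The first eigenvalue of a connected graph is simple. The multiplicity of the second one governs the problem of equiangular lines with a fixed angle, which Jiang, Tidor, Yao, Zhang, and Zhao solved by means of the following bound.

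\begin{theorem}[\cite{JTYZZ}]\label{thm:JTYZZ}
A connected $n$-vertex graph with maximum degree at most $\Delta$ has second eigenvalue multiplicity $O_\Delta(n/\log\log n)$.
\end{theorem}

Haiman, Schildkraut, Zhang, and Zhao \cite{HSZZ} constructed connected graphs of maximum degree $4$ with multiplicity at least $\sqrt{n/\log_2 n}$, and Cayley graphs with multiplicity at least $n^{2/5}-1$. They asked whether $\sqrt n$ can be exceeded and whether there is an upper bound $n^{1-c}$.

An older line of work bounds the multiplicity by topology instead of size. Cheng \cite{Che76} proved that the first nonzero Laplace eigenvalue of any metric on the sphere has multiplicity at most $3$, and the same bound holds for $3$-connected planar graphs \cite{CdV90,vdH95}. It is natural to look for the general principle.

\begin{question}\label{q:main}
What structure must a graph contain in order to have high second eigenvalue multiplicity?
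\end{question}

\begin{remark}
(a) There are bounds in terms of the genus for surfaces \cite{Che76,Bes80} and for embedded graphs \cite{LLMY}. Ge and Liu \cite{GL25} gave a bound in terms of the maximum degree and the cyclomatic number. These arguments use nodal domains.

(b) Lee and Makarychev \cite{LM08} bounded the multiplicity for Cayley graphs in terms of the doubling constant. \cref{thm:JTYZZ} has been improved for regular graphs \cite{MRS21} and for growing degrees \cite{BB24}.

(c) For graphs with an excluded minor, Biswal, Lee, and Rao \cite{BLR10} bounded the \emph{size} of the second Laplacian eigenvalue. Their result does not control its multiplicity.
\end{remark}

A star with $\Delta\ge2$ leaves has second eigenvalue multiplicity $\Delta-1$. Our main theorem says that once the multiplicity is too large to be explained by a star, the graph contains every graph of nearly that size as a minor.

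\begin{theorem}\label{thm:minor}
There is an absolute constant $c>0$ with the following property. Let $G$ be a connected weighted graph with maximum degree $\Delta$ and second eigenvalue multiplicity $m\ge 2\Delta$. Then every graph with at most $cm/\log m$ edges and no isolated vertices is a minor of $G$.
\end{theorem}

There is no dependence on the number of vertices or on the weights. The proof also allows arbitrary diagonal entries, so it applies to Laplacians and to discrete Schr\"odinger operators.

To show that \cref{thm:minor} is tight up to a factor $m^{o(1)}$, we need graphs whose multiplicity is nearly as large as their number of edges. The construction below also answers the two questions from \cite{HSZZ} mentioned above.

\begin{theorem}\label{thm:construction}
There is an absolute constant $C$ such that for all large $n$, some connected unweighted graph with at most $n$ vertices and maximum degree $4$ has second eigenvalue multiplicity at least $n\exp(-C(\log n)^{2/3})$.
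\end{theorem}

A graph with fewer edges than $H$ has no $H$-minor. So the two theorems together give the following version of Cheng's theorem for an arbitrary excluded minor.

\begin{corollary}\label{cor:excluded}
Fix $\Delta\ge4$. Let $H$ be a graph with $h$ edges and no isolated vertices. The maximum second eigenvalue multiplicity of a connected $H$-minor-free graph with maximum degree at most $\Delta$ is $h^{1+o(1)}$ as $h\to\infty$, uniformly in $H$.
\end{corollary}

\subsection{A characterization}

Multiplicities are easily destroyed by changing a graph slightly, so we measure what a graph can support. For a graph $G$ with at least one edge, let
\begin{itemize}
\item $m^*(G)$ be the largest second eigenvalue multiplicity of a connected subgraph of $G$ with positive edge weights, and
\item $u(G)$ be the largest $s$ such that every graph with at most $s$ edges and no isolated vertices is a minor of $G$.
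\end{itemize}
Up to polylogarithmic factors, $u(G)$ is the size of the largest bounded degree expander that is a minor of $G$ (see \cite{KR96,CN19}). The next theorem answers \cref{q:main} up to a subpolynomial factor.

\begin{theorem}\label{thm:char}
There is an absolute constant $C$ such that for every graph $G$ with at least one edge, writing $p=\Delta(G)+u(G)$,
\[
p\exp\bigl(-C(\log p)^{2/3}\bigr)\le m^*(G)\le Cp\log p .
\]
\end{theorem}

For the Colin de Verdi\`ere number $\mu(G)$ \cite{CdV90}, whose definition we recall in \cref{sec:embedding}, the degree can be dropped.

\begin{theorem}\label{thm:cdv}
There is an absolute constant $C$ such that if $H$ has $h\ge2$ edges and no isolated vertices, then every connected $H$-minor-free graph $G$ has $\mu(G)\le Ch\log h$.
\end{theorem}

In lattices, the upper bound is nearly attained without weights.

\begin{theorem}\label{thm:lattice}
Fix $d\ge3$. The maximum second eigenvalue multiplicity of a connected induced subgraph of $\ZZ^d$ with at most $n$ vertices is $n^{1-1/d+o(1)}$.
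\end{theorem}

We do not know whether the logarithm in \cref{thm:minor} is needed. A counting argument gives $u(G)=O(n/\log n)$ for bounded degree $n$-vertex graphs, so \cref{thm:minor} falls just short of implying \cref{thm:JTYZZ}. Our graphs are not vertex-transitive, and we do not settle the question of \cite{HSZZ} on Cayley graphs.

\subsection*{Organization}
In \cref{sec:embedding} we turn the second eigenspace into a well spread map to a sphere. In \cref{sec:minor} we use this map to build minors, proving \cref{thm:minor,thm:cdv}. We prove \cref{thm:construction,thm:char} in \cref{sec:construction} and \cref{thm:lattice} in \cref{sec:lattice}.

\section{A balanced map to the sphere}\label{sec:embedding}

A basis of the second eigenspace assigns a vector in $\RR^m$ to each vertex. Projecting these vectors to the unit sphere gives new edge weights and a new vertex measure, which satisfy a Poincar\'e inequality whatever the basis. We will choose the basis by a minimization that forces every cap of the sphere of a fixed angular radius less than $\pi/2$ to have measure $O(1/m)$. Balancing a map in this way goes back to Hersch \cite{Her70}; balancing by a linear transformation appears in \cite{BLY94,For02}. Here the measure depends on the transformation, and the main point is to rule out degeneration.

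\medskip

Let $G=(V,E)$ be connected. Call a real symmetric matrix $M$ indexed by $V$ \emph{admissible} if $M_{xy}=-c_{xy}<0$ for $xy\in E$, all other off-diagonal entries vanish, and $M$ has exactly one negative eigenvalue, counted with multiplicity. If $A$ is a weighted adjacency matrix of $G$, then $\lambda_2I-A$ is admissible, and its nullity is the second eigenvalue multiplicity.

We say that $M$ has the \emph{strong Arnold property} if there is no nonzero symmetric matrix $Y$ with $MY=0$ and with $Y_{xy}=0$ whenever $x=y$ or $xy\in E$. The largest nullity of an admissible matrix with this property is $\mu(G)$.

For $S\subseteq V$, call a component $C$ of $G-S$ \emph{critical} if the principal submatrix $M[C]$ is positive semidefinite and singular. By the Perron--Frobenius theorem, this happens exactly when $M[C]$ has a positive null vector $p_C$, which then spans its kernel. We extend $p_C$ by zero to $V$. The next lemma is a form of van der Holst's lemma \cite{vdH95,HLS99}.

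\begin{lemma}\label{lem:critical}
Let $M$ be admissible, and suppose that $G-S$ has $k\ge1$ critical components.
\begin{enumerate}
\item[(a)] The vectors in $\ker M$ that vanish on $S$ form a space of dimension at most $k$.
\item[(b)] We have $k\le\Delta(G)$. If $M$ has the strong Arnold property, then $k\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi>0$ be an eigenvector for the negative eigenvalue. For $f\perp\psi$ we have $f^TMf\ge0$, with equality only if $Mf=0$. Fix a critical component $C$. The vector $Mp_C$ is supported exactly on the neighbors of $C$ in $S$. There is at least one such neighbor, since $C\ne V$.

Let $f$ be supported on another component $C'$, and choose $t$ with $f-tp_C\perp\psi$. Then
\[
0\le(f-tp_C)^TM(f-tp_C)=f^TMf .
\]
So $M[C']$ is positive semidefinite. A vector in $\ker M$ that vanishes on $S$ restricts to a null vector on each component, so it is a combination of the vectors $p_{C'}$ with $C'$ critical. This proves (a).

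If $C'\neq C$ is critical and $f=p_{C'}$, then $t>0$ and equality holds, so $Mp_{C'}=tMp_C$. Hence all critical components have the same neighbors in $S$, and $k\le\Delta(G)$. If there are four critical components, we obtain nonzero vectors $f_1=p_{C_1}-tp_{C_2}$ and $f_2=p_{C_3}-t'p_{C_4}$ in $\ker M$. Then $Y=f_1f_2^T+f_2f_1^T$ violates the strong Arnold property.
\end{proof}

Here is the result of this section. Sums over $xy$ run over edges, each counted once.

\begin{proposition}\label{prop:embedding}
Let $M$ be admissible with nullity $m\ge2K$, where $K\ge1$ is an integer and $G-S$ has at most $K$ critical components for every $S$. Then there are an induced subgraph $G_0$ of $G$, weights $\kappa_{xy}>0$ on its edges, and unit vectors $z_x\in\RR^m$ at its vertices, with the following properties. Put
\[
\ell_{xy}=\abs{z_x-z_y},\qquad \nu(x)=\frac12\sum_{y\sim x}\kappa_{xy}\ell_{xy}^2,\qquad \cE(f)=\sum_{xy}\kappa_{xy}(f(x)-f(y))^2 .
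\]
Then $\nu$ is a probability measure on $V(G_0)$, and
\begin{enumerate}
\item[(a)] $\Var_\nu f\le\cE(f)$ for every $f\colon V(G_0)\to\RR$;
\item[(b)] for every unit vector $e\in\RR^m$, the function $\varphi(x)=\ang{e,z_x}$ satisfies
\[
\sum_x\nu(x)\varphi(x)^2=\cE(\varphi)\le 2/m .
\]
\end{enumerate}
\end{proposition}

Fix a basis of $\ker M$, and let $v_x\in\RR^m$ list the values of its elements at $x$. These vectors span $\RR^m$ and satisfy
\begin{equation}\label{eq:null}
M_{xx}v_x=\sum_{y\sim x}c_{xy}v_y .
\end{equation}
For an $m\times m$ matrix $T$, define
\[
\Phi(T)=\sum_{xy}c_{xy}\bigl(\abs{Tv_x}\abs{Tv_y}-\ang{Tv_x,Tv_y}\bigr).
\]
Every term is nonnegative, and $\Phi$ is continuous and homogeneous of degree $2$.

\begin{lemma}\label{lem:coercive}
Under the hypotheses of \cref{prop:embedding}, $\inf_{T\in\SL_m(\RR)}\Phi(T)>0$.
\end{lemma}

\begin{proof}
Suppose that $\Phi(T)\to0$ along a sequence in $\SL_m(\RR)$. Let $s_1\ge\dots\ge s_m$ be the singular values of $T$. Since $s_1\ge1$ and $K\le m-K$,
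\[
1=s_1\cdots s_m\le s_1^Ks_{K+1}^{m-K}\le(s_1s_{K+1})^{m-K}.
\]
So $s_1s_{K+1}\ge1$. We will show that $\Phi(T)$ is at least a positive constant times $s_1s_{K+1}$ along a subsequence, which is a contradiction.

Pass to a subsequence along which $T/s_1$ converges to a matrix $T_\infty\ne0$. Then $\Phi(T_\infty)=0$. Put $\bar v_x=T_\infty v_x$. Let $U=\{x:\bar v_x\ne0\}$, which is nonempty, and let $S$ be the set of vertices outside $U$ with a neighbor in $U$. Take a component $C$ of $G[U]$; it is also a component of $G-S$. As $\Phi(T_\infty)=0$, the vectors $\bar v_x$ with $x\in C$ are positive multiples of one another. By \eqref{eq:null}, $(\abs{\bar v_x})_{x\in C}$ is then a positive null vector of $M[C]$. So $C$ is critical.

By \cref{lem:critical}(a), the vectors $v_y$ with $y\in S$ span a fixed subspace of dimension at least $m-K$. This subspace meets the span of the top $K+1$ right singular vectors of $T$ in a unit vector $e$, and $\abs{Te}\ge s_{K+1}$. We can write $e$ as a combination of the $v_y$, $y\in S$, with coefficients bounded independently of $T$. After passing to a further subsequence, there are a fixed $y\in S$ and a constant $\gamma>0$ with $\abs{Tv_y}\ge\gamma s_{K+1}$.

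Keeping only the edges at $y$ and using \eqref{eq:null}, we obtain
\[
\Phi(T)\ge\abs{Tv_y}\Bigl(\sum_{x\sim y}c_{xy}\abs{Tv_x}-M_{yy}\abs{Tv_y}\Bigr).
\]
The expression in parentheses, divided by $s_1$, tends to $\sum_{x\sim y}c_{xy}\abs{\bar v_x}>0$, because $\bar v_y=0$ and $y$ has a neighbor in $U$. This gives the required bound.
\end{proof}

\begin{proof}[Proof of \cref{prop:embedding}]
By \cref{lem:coercive}, the function $\Phi(T)\tr(TT^T)$ attains its minimum on $\SL_m(\RR)$. Let $T$ be a minimizer. Multiplying $M$ by a positive scalar, we may assume that $\Phi(T)=1/2$. Let $G_0$ be induced by the vertices with $v_x\ne0$, and put
\[
w_x=Tv_x,\qquad z_x=\frac{w_x}{\abs{w_x}},\qquad \kappa_{xy}=c_{xy}\abs{w_x}\abs{w_y},\qquad \Sigma=\sum_{xy}\kappa_{xy}(z_x-z_y)(z_x-z_y)^T.
\]
Edges outside $G_0$ contribute nothing to $\Phi$. Thus $\sum_x\nu(x)=\tr\Sigma=2\Phi(T)=1$.

For a symmetric matrix $P$ of trace zero, differentiation gives
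\[
\frac{d}{dt}\Big|_{t=0}\Phi(e^{tP}T)=\sum_{xy}\kappa_{xy}\bigl(z_x^TPz_x+z_y^TPz_y-2z_x^TPz_y\bigr)=\tr(P\Sigma).
\]
Minimality therefore implies that $\Sigma+TT^T/\tr(TT^T)$ is orthogonal to all such $P$. This matrix has trace $2$, so it equals $(2/m)I$. In particular,
\begin{equation}\label{eq:isotropic}
e^T\Sigma e\le 2/m\qquad\text{for every unit vector }e.
\end{equation}

Equation \eqref{eq:null} gives $M_{xx}\abs{w_x}^2z_x=\sum_{y\sim x}\kappa_{xy}z_y$. Taking the inner product with $z_x$, we find that
\begin{equation}\label{eq:harmonic}
M_{xx}\abs{w_x}^2=\sum_{y\sim x}\kappa_{xy}-\nu(x),\qquad\text{and hence}\qquad \sum_{y\sim x}\kappa_{xy}(z_x-z_y)=\nu(x)z_x .
\end{equation}
The second identity gives $\sum_x\nu(x)\varphi(x)^2=\cE(\varphi)=e^T\Sigma e$, so (b) follows from \eqref{eq:isotropic}.

Given $f$, let $\tilde f(x)=\abs{w_x}f(x)$ on $G_0$ and $\tilde f(x)=0$ elsewhere. The first identity in \eqref{eq:harmonic} gives
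\[
\tilde f^TM\tilde f=\cE(f)-\sum_x\nu(x)f(x)^2 .
\]
So the quadratic form on the right has no two-dimensional negative definite subspace. It is negative on the constant function $1$. With respect to this form, every $f$ of $\nu$-mean zero is orthogonal to $1$, so the form is nonnegative on such $f$. This is (a).
\end{proof}

\section{Building the minor}\label{sec:minor}

We now prove \cref{thm:minor,thm:cdv}. By \cref{lem:critical}(b), they follow from the next result with $K=\Delta$ and $K=3$, respectively.

\begin{theorem}\label{thm:minor-general}
There is an absolute constant $c>0$ such that, under the hypotheses of \cref{prop:embedding}, every graph $H$ with at most $cm/\log m$ edges and no isolated vertices is a minor of $G$.
\end{theorem}

We embed the vertices of $H$ one at a time, as in the separator theorems of Alon, Seymour, and Thomas \cite{AST90} and Plotkin, Rao, and Smith \cite{PRS94}. The difference is that a branch set may have arbitrarily many vertices, so we charge for its capacity instead. \cref{prop:embedding}(b) makes paths cheap, and \cref{prop:embedding}(a) says that cheap sets cannot separate the graph.

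\medskip

Throughout this section we work in $G_0$. For $W\subseteq V(G_0)$, let $\cE_W$ be the part of $\cE$ coming from edges inside $W$. For $S\subseteq W$, define
\[
\cost_W(S)=\min\Bigl\{\cE_W(f)+\sum_{x\in W}\nu(x)f(x)^2\ :\ f\colon W\to[0,1],\ f=1\text{ on }S\Bigr\}
\]
and $\capa_W(S)=\cost_W(S)-\nu(S)\ge0$. The function $\cost_W$ is monotone. It is also subadditive, as one sees by taking the pointwise maximum of test functions. Call $W$ \emph{robust} if
\[
\capa_W(R)>\nu(R)/200\qquad\text{for every nonempty $R\subseteq W$ with $\nu(R)\le2/3$.}
\]

\begin{lemma}\label{lem:path}
There is an absolute constant $C_0$ such that if $W$ is robust, then any two vertices $a,b\in W$ lie in a connected set $P\subseteq W$ with $\cost_W(P)\le C_0(\log m)/m$.
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the distance from $a$ to $x$ in $G_0[W]$ with edge lengths $\ell_{xy}\in[0,2]$. Let $B(r)=\{x\in W:\rho(x)\le r\}$ and $\beta(r)=\nu(B(r))$. For $r\ge0$, consider the test function
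\[
f=\min\{1,\max\{0,r+1-\rho\}\}.
\]
It changes by at most $\ell_{xy}$ along an edge $xy$, and it is constant on the edge unless one endpoint lies in $B(r+3)\setminus B(r)$. By the definition of $\nu$, we have $\cE_W(f)\le2(\beta(r+3)-\beta(r))$. Hence
\begin{equation}\label{eq:ball}
\capa_W(B(r))\le3\bigl(\beta(r+3)-\beta(r)\bigr).
\end{equation}
Robustness now gives $\beta(r+3)>(1+\frac1{600})\beta(r)$ whenever $\beta(r)\le2/3$.

Since $\beta$ takes finitely many values, it eventually exceeds $2/3$. Let $r$ be the least nonnegative multiple of $3$ with $\beta(r)>1/m$, and let $k=\lceil\log m/\log(1+\frac1{600})\rceil$. Then $\beta(r+3k)>2/3$. The same argument gives a ball around $b$ of measure greater than $2/3$, and the two balls share a vertex. By symmetry, it suffices to bound the cost of a shortest path $Q$ from $a$ to a vertex of $B(r+3k)$.

If $r\ge6$, then \eqref{eq:ball} gives
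\[
\cost_W\bigl(Q\cap B(r-6)\bigr)\le\cost_W(B(r-6))\le3\beta(r-3)\le3/m .
\]
The rest of $Q$, which is all of $Q$ if $r<6$, is covered by at most $3k+6$ subpaths of length at most $1$. Fix such a subpath and a vertex $q$ on it. Every vertex $x$ of the subpath has $\abs{z_x-z_q}\le1$, so $\varphi(x)=\ang{z_q,z_x}\ge1/2$. By \cref{prop:embedding}(b), the test function $\min\{1,\max\{0,2\varphi\}\}$ shows that the subpath has cost at most $16/m$. Altogether $\cost_W(Q)\le(48k+99)/m$.
\end{proof}

\begin{proof}[Proof of \cref{thm:minor-general}]
Take $c=1/(400C_0)$, and assume that $H$ has an edge. We maintain a set $W\subseteq V(G_0)$, a set $I\subseteq V(H)$, and disjoint connected \emph{branch sets} $B_i\subseteq V(G_0)\setminus W$ for $i\in I$. They have the following properties.
\begin{itemize}
\item If $i,j\in I$ are adjacent in $H$, then some edge joins $B_i$ to $B_j$.
\item Each $B_i$ has a neighbor in $W$.
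\item $\nu(W)\ge19/20$.
\end{itemize}
Start with $W=V(G_0)$ and $I=\emptyset$. At each step, do one of the following.
\begin{enumerate}
\item[(i)] If $W$ is not robust, remove from $W$ a nonempty set $R$ with $\nu(R)\le2/3$ and $\capa_W(R)\le\nu(R)/200$.
\item[(ii)] If $W$ is robust, pick $i\in V(H)\setminus I$ and $a\in W$. For each $j\in I$ adjacent to $i$, use \cref{lem:path} to join $a$ to a vertex of $W$ with a neighbor in $B_j$. Let $B_i$ be the union of these connected sets, or $\{a\}$ if there are none. Then
\[
\cost_W(B_i)\le\deg_H(i)\,C_0(\log m)/m .
\]
Add $i$ to $I$ and remove $B_i$ from $W$. If now $I=V(H)$, stop, as we have found an $H$-minor.
\end{enumerate}
After the step, delete from $I$ every $j$ for which $B_j$ has no neighbor in $W$. The vertices of such a set $B_j$ are not returned to $W$.

Every step makes $W$ smaller. So it is enough to check that the three properties are preserved, and only the last one is not immediate.

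Consider the state after a step. Let $\mathcal S$ consist of all sets removed so far by steps of type (i), together with the current branch sets. For $S\in\mathcal S$, let $W_S$ be the value of $W$ just before $S$ was removed, and let $f_S$ attain $\cost_{W_S}(S)$. The sets of type (i) are disjoint, and the branch sets correspond to distinct vertices of $H$. Therefore
\[
\sum_{S\in\mathcal S}\capa_{W_S}(S)\le\frac1{200}+2\abs{E(H)}\,C_0\frac{\log m}{m}\le\frac1{100}.
\]

Define $g=1-\max_{S\in\mathcal S}f_S$ on $W$, with an empty maximum read as $0$, and $g=0$ outside $W$. For an edge $xy$ inside $W$,
\[
(g(x)-g(y))^2\le\sum_{S\in\mathcal S}(f_S(x)-f_S(y))^2 .
\]
Now let $xy$ be an edge with $x\in W$ and $y\notin W$. Discarded branch sets have no neighbors in $W$, so $y$ lies in some $S\in\mathcal S$. The edge then lies inside $W_S$, and
\[
0\le g(x)-g(y)\le f_S(y)-f_S(x).
\]
Since also $W\subseteq W_S\setminus S$ for every $S\in\mathcal S$, we conclude that
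\[
\cE(g)+\sum_x\nu(x)\bigl(1_W(x)-g(x)\bigr)^2\le\sum_{S\in\mathcal S}\capa_{W_S}(S)\le\frac1{100}.
\]
By \cref{prop:embedding}(a) and the triangle inequality, the standard deviation of $1_W$ is at most $\frac1{10}+\frac1{10}$. That is, $\nu(W)(1-\nu(W))\le1/25$, so $\nu(W)<1/20$ or $\nu(W)>19/20$. The step removed a set of measure at most $2/3$ from a set of measure at least $19/20$. Hence $\nu(W)>19/20$.
\end{proof}

\section{The construction}\label{sec:construction}

In this section we prove \cref{thm:construction,thm:char}. We take an abelian cover of a binary tree with a loop at each leaf, and replace every edge by a long path. The cover is defined by a linear code. Each codeword gives one eigenvalue near the top of the spectrum, and codewords of smaller weight give larger eigenvalues. We choose the code so that a large fraction of its words have minimum weight and are equivalent under automorphisms of the tree. Their eigenvalues are then exactly equal.

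Subdividing edges to arrange the order of eigenvalues is an idea from \cite{HSZZ}. Codes with many words of minimum weight also account for large multiplicities in dense examples such as Wenger graphs \cite{CLL14}.

\medskip

Multigraphs may have loops, and a loop contributes $2$ to the degree and to the diagonal of the adjacency matrix. Write $X^{(L)}$ for the graph obtained from a multigraph $X$ by replacing each edge by a path with $L\ge3$ edges.

\begin{construction}\label{con:cover}
Let $\mathcal T$ be the complete binary tree of depth $h\ge1$, with root $o$ and leaf set $\{0,1\}^h$. Let $\Lambda\ne0$ be a finite vector space over $\FF_2$, and let $\omega\colon\{0,1\}^h\to\Lambda$ be a labeling whose image spans $\Lambda$. The multigraph $X$ consists of one copy of $\mathcal T$ for each $g\in\Lambda$, a loop at each root, and an edge from $(\sigma,g)$ to $(\sigma,g+\omega(\sigma))$ for each pair of a leaf $\sigma$ and an element $g\in\Lambda$. Thus a leaf carries a loop or a double edge. The multigraph $X$ is connected, its roots have degree $4$, and its other vertices have degree $3$.

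Each $\chi\in\Lambda^*$ gives a sign pattern $\sigma\mapsto(-1)^{\chi(\omega(\sigma))}$ on the leaves. Let $F(\chi)$ be the sum of these signs. Call two functionals \emph{equivalent} if their patterns differ by an automorphism of $\mathcal T$.
\end{construction}

\begin{theorem}\label{thm:cover}
In \cref{con:cover}, suppose that the maximum of $F$ on $\Lambda^*\setminus\{0\}$ is attained by exactly $m$ functionals, all equivalent. Let $L\ge8h+17$. Then $X^{(L)}$ has second eigenvalue multiplicity $m$. Moreover, the simple graph underlying $X$ has an admissible matrix with positive diagonal and nullity $m$.
\end{theorem}

\begin{proof}
Let $\lambda=\alpha+\alpha^{-1}$ with $\alpha\in[3/2,2]$, and put
\[
a=\frac{\alpha^{L-1}-\alpha^{1-L}}{\alpha^L-\alpha^{-L}},\qquad b=\frac{\alpha-\alpha^{-1}}{\alpha^L-\alpha^{-L}},\qquad t=\frac{\lambda-3a}{b}.
\]
On the interior of each path, the matrix $\lambda I-A_{X^{(L)}}$ is positive definite, and the corner entries of its inverse are $a$ on the diagonal and $b$ off it. Eliminating these vertices (compare \cite[Section 3]{HSZZ}) leaves the Schur complement
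\[
M=\lambda I-aD_X-bA_X,
\]
where $D_X$ is the degree matrix. So $M$ has the same nullity and the same number of negative eigenvalues as $\lambda I-A_{X^{(L)}}$.

The Fourier transform on $\Lambda$ splits $M$ into blocks
\[
M_\chi=b\Bigl(tI-A_\chi-\frac ab\,e_oe_o^T\Bigr),\qquad\chi\in\Lambda^*.
\]
Here $A_\chi$ is the adjacency matrix of $\mathcal T$ with diagonal entry $2$ at the root and $2(-1)^{\chi(\omega(\sigma))}$ at the leaf $\sigma$. We have $\norm{A_\chi}\le4$. Since $a<\alpha^{-1}$ and $b\le\alpha^{1-L}$,
\[
t>\tfrac16(3/2)^{L-1}>2^{4h+5}.
\]
Thus $tI-A_\chi$ is positive definite. Let
\[
G_\chi=e_o^T(tI-A_\chi)^{-1}e_o=\sum_{j\ge0}(A_\chi^j)_{oo}\,t^{-j-1}.
\]
The block $M_\chi$ is positive definite if $aG_\chi<b$. It is positive semidefinite with nullity one if $aG_\chi=b$. It is nonsingular with exactly one negative eigenvalue if $aG_\chi>b$.

Equivalent functionals have the same $G_\chi$. The entry $(A_\chi^j)_{oo}$ does not depend on $\chi$ for $j\le2h$, and it equals a constant plus $2F(\chi)$ for $j=2h+1$. So if $F(\chi)>F(\chi')$, then
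\begin{equation}\label{eq:order}
G_\chi-G_{\chi'}\ge2t^{-2h-2}-2\sum_{j\ge2h+2}4^jt^{-j-1}\ge2t^{-2h-2}\bigl(1-2^{4h+5}/t\bigr)>0 .
\end{equation}

Let $\chi_*$ be one of the $m$ maximizers. We have
\[
\frac ab\,G_{\chi_*}=\frac{a}{\lambda-3a}\cdot tG_{\chi_*},\qquad 0.9<tG_{\chi_*}<1.1 .
\]
At $\alpha=3/2$ we have $a>0.6$, so this expression exceeds $1$. At $\alpha=2$ we have $a<1/2$, so it is less than $1$. Choose $\alpha$ where it equals $1$. As the labels span $\Lambda$, we have $F(0)>F(\chi_*)$. By \eqref{eq:order}, the block $M_0$ is nonsingular with one negative eigenvalue, the blocks of the $m$ maximizers are positive semidefinite with nullity one, and all other blocks are positive definite. Hence $\lambda$ is the second eigenvalue of $X^{(L)}$, with multiplicity $m$.

The matrix $M$ is admissible for the simple graph underlying $X$. Its diagonal entries away from the roots are at least $b(t-2)>0$. Its diagonal entry at a root equals $(M_{\chi_*})_{oo}$, which is positive because $M_{\chi_*}$ is positive semidefinite and its row $o$ is nonzero.
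\end{proof}

We apply \cref{thm:cover} to the rank-metric codes of Delsarte \cite{Del78} and Gabidulin \cite{Gab85}.

\begin{proposition}\label{prop:code}
For every sufficiently large $N$, there is an instance of \cref{con:cover} satisfying the hypothesis of \cref{thm:cover} in which $X$ has at most $N$ vertices, $h=O((\log N)^{2/3})$, and
\[
m\ge N\exp\bigl(-O((\log N)^{2/3})\bigr).
\]
\end{proposition}

\begin{proof}
Let $k\ge2$, $\delta=\lfloor\sqrt k\rfloor$ and $r=k-\delta$. Let $\cC$ be the space of $\FF_2$-bilinear forms on $\FF_{2^k}$ given by
\[
B(x,y)=\Tr\Bigl(y\sum_{i=0}^{\delta}a_ix^{2^i}\Bigr),\qquad a_0,\dots,a_\delta\in\FF_{2^k}.
\]
A nonzero polynomial $\sum_ia_ix^{2^i}$ has at most $2^\delta$ roots. So $\dim\cC=k(\delta+1)$, and every nonzero form in $\cC$ has rank at least $r$. For each $\delta$-dimensional $\FF_2$-subspace $U$, the polynomial $\prod_{\xi\in U}(x-\xi)$ has the above shape and gives a form of rank $r$. There are therefore at least $2^{\delta(k-\delta)}$ forms of rank $r$.

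Given vectors $e_1,\dots,e_r$ and $f_1,\dots,f_r$, let $B_i$ be the matrix $(B(e_p,f_q))_{p,q\le i}$. Call $B$ \emph{generic} if it has rank $r$ and $B_1,\dots,B_r$ are all invertible. Fix $B$ of rank $r$, and choose the vectors independently and uniformly. Suppose that $B_i$ is invertible, where $0\le i<r$. By the Schur complement formula, $\det B_{i+1}=B'(e_{i+1},f_{i+1})$, where $B'$ differs from $B$ by a form of rank at most $i$. Since $B'\ne0$, this determinant is nonzero with probability at least $1/4$. Hence some choice of the vectors makes at least
\[
4^{-k}2^{\delta(k-\delta)}\ge2^{k\delta-3k}
\]
forms generic. For this choice, the $e_p$ are linearly independent, and so are the $f_q$. Extend both lists to bases. Write the first argument of a form in the basis $(e_p)$ and the second in the basis $(f_q)$.

Take $\Lambda=\cC^*$, so that $\Lambda^*=\cC$, and take $h=4k$. Identify the leaves with triples $(i,x,y)$, where $1\le i\le2^{2k}$ and $x,y\in\FF_2^k$. The path from the root to a leaf reads the bits of $i-1$, then $x_k,\dots,x_1$, and then $y_k,\dots,y_1$. Label $(i,x,y)$ by $0$ if $i\le r$ and both $x$ and $y$ are supported on the first $i$ coordinates. Otherwise label it by the functional $B\mapsto B(x,y)$. The labels span $\Lambda$, and
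\[
F(B)=2^{2k}\cdot2^{2k-\rk B}+\sum_{i=1}^r\bigl(2^{2i}-2^{2i-\rk B_i}\bigr).
\]
The sum over $i$ lies in $[0,2^{2k+1})$. The first term drops by at least $2^{3k}$ when the rank exceeds $r$. So the maximizers of $F$ on $\cC\setminus\{0\}$ are exactly the generic forms.

By Gaussian elimination, the matrix of a generic form is $P^TDQ$, where $P$ and $Q$ are upper unitriangular and $D=\operatorname{diag}(1,\dots,1,0,\dots,0)$ has rank $r$. The map $(i,x,y)\mapsto(i,Px,Qy)$ is induced by an automorphism of $\mathcal T$, since each new bit is the old bit plus a function of bits read earlier. This map preserves the conditions on supports. It therefore carries the sign pattern of the form to a pattern that depends only on $D$. So all generic forms are equivalent.

Finally, $X$ has at most $2^{k\delta+5k+1}$ vertices, and $m\ge2^{k\delta-3k}$. The exponent $k\delta$ is $\Theta(k^{3/2})$ and increases by $O(k)$ when $k$ increases by one. Take the largest $k$ with $2^{k\delta+5k+1}\le N$.
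\end{proof}

\begin{proof}[Proof of \cref{thm:construction}]
Apply \cref{prop:code} with $N=\lfloor n/\log n\rfloor$, and take $L=8h+17$. Then $X^{(L)}$ has at most $N+2NL\le n$ vertices when $n$ is large, and \cref{thm:cover} gives the claimed multiplicity.
\end{proof}

\begin{proof}[Proof of \cref{thm:char}]
Suppose that a connected weighted subgraph of $G$ has second eigenvalue multiplicity $m$. By \cref{thm:minor}, either $m<2\Delta(G)$ or $\lfloor cm/\log m\rfloor\le u(G)$. This gives the upper bound.

Edges and stars show that $m^*(G)\ge\max\{1,\Delta(G)-1\}$. For the lower bound we may therefore assume that $u(G)\ge p/2$ and that $p$ is large. Apply \cref{prop:code} with $N=\lfloor u(G)/2\rfloor$. The simple graph $X_0$ underlying $X$ has maximum degree $3$ and at most $u(G)$ edges. So $X_0$ is a minor of $G$, and as its maximum degree is $3$, some subgraph $G'$ of $G$ is a subdivision of $X_0$.

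Let $M$ be the matrix from \cref{thm:cover}. Suppose that an edge of $X_0$ with entry $-c_{xy}$ becomes a path with $j$ edges. Give these edges the entry $-jc_{xy}$, give the interior vertices the diagonal entry $2jc_{xy}$, and add $(j-1)c_{xy}$ to the diagonal at both ends. The resulting matrix $M'$ is positive definite on the interior vertices, and its Schur complement is $M$. So $M'$ is admissible for $G'$, with nullity $m$ and positive diagonal $D'$. Then $(D')^{-1/2}M'(D')^{-1/2}=I-A'$, where $A'$ is a weighted adjacency matrix of $G'$. Its second eigenvalue is $1$, with multiplicity $m$.
\end{proof}

\section{Lattices}\label{sec:lattice}

In this section we prove \cref{thm:lattice}. Since weights are not allowed, we need to draw $X$ in $\ZZ^d$ with all edges of exactly the same length. This is a variant of the embedding theorem of Kolmogorov and Barzdin \cite{KB67}. We use the routing theorem of Alon, Chung, and Graham \cite{ACG94}: every permutation of the grid $[s]^{d-1}$ can be carried out in $(2d-3)s$ rounds, each of which swaps the endpoints of the edges of a matching.

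\begin{lemma}\label{lem:draw}
Fix $d\ge3$. For every $N$ there is $L=\Theta_d(N^{1/(d-1)})$ with the following property. If $X$ is a multigraph with at most $N$ vertices and maximum degree at most $4$, then $X^{(L)}$ is isomorphic to an induced subgraph of $\ZZ^d$.
\end{lemma}

\begin{proof}
Let $s$ be the least even integer with $s^{d-1}\ge4N$, and let $\tau=(2d-3)s$. Partition $[s]^{d-1}$ into $2\times2$ squares in the first two coordinates. Also partition it into dominoes in the first coordinate. Give each vertex of $X$ a square, whose corners represent its half-edges. Give each edge of $X$ a domino, whose two points represent its half-edges. Choose a permutation of the grid that carries the first position of each half-edge to its second position, and carry it out in $\tau$ rounds.

Scale the grid by $4$, and regard the last coordinate of $\ZZ^d$ as height. Draw round $j$ between heights $4j-4$ and $4j$, measuring heights below from $4j-4$. If $p$ and $q$ are swapped, let $e$ be a horizontal coordinate vector perpendicular to $q-p$. Draw the path with turning points
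\[
(p,0),\ (p,1),\ (p+e,1),\ (p+e,2),\ (q+e,2),\ (q+e,3),\ (q,3),\ (q,4),
\]
and the corresponding path from $q$ to $p$ using $-e$. If $p$ is not moved, draw
\begin{multline*}
(p,0),\ (p,1),\ (p+e_1,1),\ (p+e_1+e_2,1),\ (p+e_1+e_2,2),\\
(p+e_1-e_2,2),\ (p+e_1-e_2,3),\ (p+e_1,3),\ (p,3),\ (p,4).
\end{multline*}
Each of these paths has length $10$. The two paths of a swap are disjoint. All other pairs are disjoint because each path stays within horizontal $\ell^\infty$-distance $1$ of its segment or point.

Keep only the paths followed by half-edges. At height $0$, join the center of each vertex's square to the corners it uses, by rotations of a single L-shaped path of length $4$. At height $4\tau$, join the two points of each edge's domino by a segment of length $4$. We have drawn $X^{(20\tau+12)}$ as a subgraph of $\ZZ^d$. Scaling the drawing by $2$ gives an induced copy of $X^{(40\tau+24)}$.
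\end{proof}

\begin{proof}[Proof of \cref{thm:lattice}]
Take $X$ from \cref{prop:code} and $L$ from \cref{lem:draw}. For large $N$ we have $L\ge8h+17$. Then $X^{(L)}$ is a connected induced subgraph of $\ZZ^d$ with $O_d(N^{d/(d-1)})$ vertices. By \cref{thm:cover}, its second eigenvalue multiplicity is $N^{1-o(1)}$. Taking $N$ to be a small constant times $n^{1-1/d}$ gives the lower bound.

For the upper bound, every $n$-vertex subgraph $G$ of $\ZZ^d$ has a balanced separator of size $O_d(n^{1-1/d})$ \cite{MTTV97}. Applying this recursively shows that $G$ has treewidth $O_d(n^{1-1/d})$. Treewidth is minor-monotone, and a cubic expander with $s$ edges has treewidth $\Omega(s)$. So $u(G)=O_d(n^{1-1/d})$, and \cref{thm:char} bounds the multiplicity by $O_d(n^{1-1/d}\log n)$.
\end{proof}

\end{document}
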